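\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\HJ}{\mathrm{HJ}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\cantor}{2^{\mathbb{N}}}
\newcommand{\baire}{\mathbb{N}^{\mathbb{N}}}
\newcommand{\finN}{[\mathbb{N}]^{<\omega}}
\newcommand{\infiN}{[\mathbb{N}]^{\omega}}
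\newcommand{\res}{{\upharpoonright}}

\title[Bases and selectors for tall ideals]{Bases and selectors for analytic and coanalytic tall ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a coanalytic tall ideal on $\N$ which has no tall analytic subset and does not contain the family of homogeneous sets of any Borel subset of $\infiN$. This lowers the complexity in a theorem of Greb\'ik and Uzc\'ategui from $\mathbf\Pi^1_2$ to the least possible. On the other hand, every analytic or coanalytic tall ideal has a Borel selector on some positive set. For analytic ideals the selector comes from a coloring of pairs. Hence there is no tall analytic Ramsey ideal, which answers a question of Hru\v s\'ak.
\end{abstract}

\maketitle

\section{Introduction}

Call $\C\subseteq\cantor$ \emph{tall} if each infinite subset of $\N$ has an infinite subset belonging to $\C$. A \emph{Borel selector} for $\C$ is a Borel map which chooses such a subset. The basic examples come from Ramsey theory. For $\OO\subseteq\infiN$, let $hom(\OO)$ consist of the infinite sets $y$ such that $[y]^\omega$ is contained in $\OO$ or disjoint from it. For a coloring $c:[\N]^2\to2$, let $hom(c)$ consist of the infinite monochromatic sets. Greb\'ik and Uzc\'ategui \cite{GU} proved that $hom(\OO)$ has a Borel selector when $\OO$ is clopen, and that some tall $F_\sigma$ ideal has none. They also found a tall $\mathbf\Pi^1_2$ ideal which does not contain $hom(\OO)$ for any open $\OO$, and so has no tall closed subset. Later, Greb\'ik and Vidny\'anszky \cite{GV} gave explicit tall $F_\sigma$ ideals without Borel selectors, and showed that every tall analytic ideal has a tall closed subset.

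We close the gap between these two results on closed subsets. In Theorem \ref{example} we construct \emph{a tall coanalytic ideal $\I$ which has no tall analytic subset and satisfies $hom(\OO)\not\subseteq\I$ for every Borel set $\OO$}. This is optimal in both respects. The ideal cannot be analytic, by \cite{GV}. Analytic sets $\OO$ cannot be allowed, since $hom(\infiN\setminus\I)\subseteq\I$ for every tall ideal $\I$.

It is natural to ask whether such behavior can persist on every positive set, that is, on every set outside the ideal. It does for the $\mathbf\Pi^1_2$ ideal of \cite{GU}. For colorings of pairs this is a well known problem. An ideal is \emph{Ramsey} if, for every coloring $c$, each positive set has a positive subset in $hom(c)$. There is a tall coanalytic Ramsey ideal \cite{HMTU}, and Hru\v s\'ak asked whether there is a Borel, or analytic, one (\cite[Question 5.19]{Hrusak}, \cite[Question 6.1]{HMTU}). An equivalent problem is whether the random graph ideal $\mathcal R$ is Kat\v etov below some positive restriction of each such tall ideal. Passing to a restriction is necessary, by \cite{GH}. It was known that a tall Ramsey ideal is neither $F_\sigma$ nor an analytic $P$-ideal \cite{HMTU}. The recent papers \cite{CDU,Pelayo} contain further partial results and list the problem as open. We solve it in Theorem \ref{noRamsey}: \emph{no tall analytic ideal is Ramsey}.

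For coanalytic ideals, clopen sets take the place of colorings of pairs. We prove that \emph{a coanalytic ideal either is contained in an $F_\sigma$ ideal or contains $hom(\OO)$ for some clopen $\OO$} (Theorem \ref{dichotomy}). It follows that every tall coanalytic $q^+$ ideal has a Borel selector. This answers the question in \cite{survey} of whether a tall Borel ideal without a Borel selector can be weakly selective or $q^+$. It also follows that no tall coanalytic ideal is Nash-Williams in the sense of \cite{CDU}. The rank of $\OO$ cannot be bounded here, as each single front admits a coanalytic counterexample \cite{GU,CDU}. Altogether, \emph{every analytic or coanalytic tall ideal has a Borel selector on some positive set} (Corollary \ref{local}). In particular, the hereditary form of the $\mathbf\Pi^1_2$ example has no coanalytic counterpart.

Several of our tools come from earlier work. The ultrafilter version of Silver's theorem is due to Louveau \cite{Louveau}, and his topologies were applied to tall ideals in \cite{KZ}. The recursion in Section \ref{sec:coan} is in the spirit of Avigad's proof of the open Ramsey theorem \cite{Avigad}. Treating each parameter on its own member of an almost disjoint family is a device from \cite{HMTU,GU,GV}. The effective analysis of homogeneous sets, and the use of sparse sets to encode hyperjumps, go back to Solovay \cite{Solovay}.

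\section{Preliminaries}

Subsets of $\N$ are identified with points of $\cantor$, and our reference for descriptive set theory is \cite{Kechris}. We write $x\subseteq^*y$ if $x\setminus y$ is finite, and $e_x$ for the increasing enumeration of $x$. Put $x/n=\{m\in x:m>n\}$. For finite $s$ put $x/s=x/\max s$, with $x/\emptyset=x$. A family is \emph{hereditary} if it is closed under subsets.

All ideals are proper and contain the finite sets, and all ultrafilters are nonprincipal. For an ideal $\I$, let $\I^+=\cantor\setminus\I$ and $\I\res a=\{x\in\I:x\subseteq a\}$. The ideal is \emph{weakly selective} if, whenever $x\in\I^+$ is partitioned into members of $\I$, some positive subset of $x$ meets each piece in at most one point. It is $q^+$ if this holds for partitions into finite sets. It is $p^+$ if for every decreasing sequence $(x_n)_n$ in $\I^+$ there is $x\in\I^+$ with $x\subseteq^*x_n$ for all $n$. Every $F_\sigma$ ideal is $p^+$ \cite[Lemma 3.3]{HMTU}.

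\begin{theorem}[Greb\'ik--Uzc\'ategui \cite{GU}]\label{uniformNW}
If $\OO\subseteq\infiN$ is clopen, then $hom(\OO)$ has a Borel selector. In particular, so does $hom(c)$ for every $c:[\N]^2\to2$.
\end{theorem}

A \emph{tree of finite sets} is a nonempty $T\subseteq\finN$ closed under initial segments. Let $[T]$ be the family of infinite sets all of whose finite initial segments lie in $T$, and put
\[
\suc_T(s)=\{n\in\N/s:s\cup\{n\}\in T\},\qquad
A^T_m=\bigcap\{\suc_T(s):s\in T,\ s\subseteq\{0,\dots,m\}\}.
\]
An infinite set $y$ \emph{diagonalizes} a sequence $(A_m)_m$ if $y/m\subseteq A_m$ for all $m\in y$. This property passes to infinite subsets, and every decreasing sequence of infinite sets has a diagonalization. An induction on initial segments shows that
\begin{equation}\label{diag}
\text{if $y$ diagonalizes $(A^T_m)_m$, then $y\setminus\{\min y\}\in[T]$.}
\end{equation}

Given an ultrafilter $\U$, we call $T$ a \emph{$\U$-tree} if $\suc_T(s)\in\U$ for all $s\in T$. A family is \emph{$\U$-large} if it contains $[T]$ for some $\U$-tree $T$. The intersection of two $\U$-trees is a $\U$-tree, so the $\U$-large families form a proper filter. If $y\in\U$, then $[y]^\omega$ is $\U$-large.

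\begin{theorem}[Louveau \cite{Louveau}; see also {\cite[Chapter 7]{Todorcevic}}]\label{Louveau}
Let $\U$ be an ultrafilter and let $\OO\subseteq\infiN$ be analytic. Then either $\OO$ or $\infiN\setminus\OO$ is $\U$-large.
\end{theorem}

The next two lemmas are standard arguments; compare \cite{KZ} and \cite[Lemma 5.1]{KS}.

\begin{lemma}\label{large}
A tall ideal $\I$ which is analytic or coanalytic is $\U$-large for every ultrafilter $\U$.
\end{lemma}

\begin{proof}
Otherwise Theorem \ref{Louveau} gives a $\U$-tree $T$ with $[T]\cap\I=\emptyset$. The sets $A^T_m$ are in $\U$, so they have a diagonalization. By tallness they have one in $\I$, and this contradicts \eqref{diag}.
\end{proof}

\begin{lemma}\label{qplus}
Let $\I$ be a $q^+$ ideal and let $T$ be a tree of finite sets with $[T]\subseteq\I$. If $y\subseteq^*A^T_m$ for all $m$, then $y\in\I$.
\end{lemma}

\begin{proof}
Suppose $y\in\I^+$. Choose $0=k_0<k_1<\cdots$ with $y\setminus A^T_{k_i}\subseteq[0,k_{i+1})$. Some positive $z\subseteq y$ meets each interval $[k_i,k_{i+1})$ at most once. Splitting $z$ according to the parity of $i$, we may assume that it never meets two consecutive intervals. If $m<n$ are in $z$ and $m\in[k_i,k_{i+1})$, then $n\ge k_{i+2}$, so $n\in A^T_{k_{i+1}}\subseteq A^T_m$. Now \eqref{diag} gives $z\in\I$, a contradiction.
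\end{proof}

We also need some effective descriptive set theory. For a real $u$, let $\omega_1^u$ be the first ordinal not recursive in $u$. Let $(S^u_e)_e$ be a standard list of trees on $\N$, uniformly recursive in $u$, such that the \emph{hyperjump} $\HJ(u)=\{e:S^u_e\text{ is well-founded}\}$ is a complete $\Pi^1_1(u)$ set, uniformly in $u$. We use the following classical facts (see \cite{Sacks}).
\begin{itemize}
\item[(E1)] The class $\Pi^1_1$ is closed under the quantifier $\exists w\in\Delta^1_1(u)$.
\item[(E2)] A nonempty $\Sigma^1_1(u)$ set of reals has a member recursive in $\HJ(u)$ (Kleene), and a member $y$ with $\omega_1^{u\oplus y}=\omega_1^u$ (Gandy).
\item[(E3)] If $u\in\Delta^1_1(v)$, then $\omega_1^u\le\omega_1^v$. If $\HJ(u)\in\Delta^1_1(v)$, then $\omega_1^u<\omega_1^v$.
\item[(E4)] A real which is the only solution of a condition arithmetical in $u$ is $\Delta^1_1(u)$.
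\end{itemize}
The relation $\omega_1^u<\omega_1^v$ is $\Pi^1_1$. Indeed, its negation says that each $v$-recursive linear order is ill-founded or isomorphic to a $u$-recursive one.

\begin{theorem}[Solovay \cite{Solovay}; see also \cite{Avigad}]\label{Solovay}
Let $z\in\infiN$ and $\F\subseteq\finN$, and let $\OO$ be the family of infinite sets with an initial segment in $\F$. If no $x\in[z]^\omega$ satisfies $[x]^\omega\cap\OO=\emptyset$, then some $x\in[z]^\omega$ in $\Delta^1_1(z,\F)$ satisfies $[x]^\omega\subseteq\OO$.
\end{theorem}

Together with (E2), this shows that if $z$ and $\F$ are $\Delta^1_1(u)$, then $z$ has a subset in $hom(\OO)$ which is recursive in $\HJ(u)$.

\section{Positive results}

In this section we find families of homogeneous sets inside tall ideals, first in the analytic case and then in the coanalytic case.

\subsection{Analytic ideals and colorings of pairs}

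Lemma \ref{large} gives information at each ultrafilter separately. Weak selectivity turns it into a statement about finite covers.

\begin{lemma}\label{cover}
Let $\I$ be a tall, analytic, weakly selective ideal and let $a\subseteq\N$. Suppose that $\I\res a\subseteq\bigcup_n\HH_n$, where each $\HH_n$ is hereditary. Then $a$ is the union of finitely many sets $b$, each of which satisfies $\I\res b\subseteq\HH_n$ for some $n$.
\end{lemma}

\begin{proof}
Call $b\subseteq a$ \emph{small} if $\I\res b\subseteq\HH_n$ for some $n$. Singletons in $a$ are small. So, if the conclusion fails, there is a nonprincipal ultrafilter $\U$ which contains $a$ and no small set. By Lemma \ref{large}, fix a $\U$-tree $T$ with $[T]\subseteq\I$.

For each $n$ the set $a\cap A^T_n$ is in $\U$, so it has a subset $x_n\in\I\setminus\HH_n$. The set $x=\bigcup_nx_n$ is contained in $a$ and, by heredity, belongs to no $\HH_n$. Hence $x\in\I^+$. By weak selectivity, some positive $y\subseteq x$ meets each set $x_n\setminus\bigcup_{k<n}x_k$ at most once. For every $m$, the set $y\setminus A^T_m$ is contained in $y\cap\bigcup_{n<m}x_n$, which is finite. So $y\in\I$ by Lemma \ref{qplus}, a contradiction.
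\end{proof}

\begin{theorem}\label{ws}
Let $\I$ be a tall, analytic, weakly selective ideal. There is a map $\pi:\N\to\cantor$ such that $y\in\I$ whenever $y$ is infinite and $(\pi(n))_{n\in y}$ converges. Consequently $hom(c)\subseteq\I$ for some $c:[\N]^2\to2$.
\end{theorem}

\begin{proof}
Fix a continuous surjection $f:\baire\to\I$. For $\tau\in\N^{<\omega}$ let
\[
\I_\tau=\{x: x\subseteq f(w)\text{ for some $w\in\baire$ extending }\tau\}.
\]
These families are hereditary, $\I_\emptyset=\I$, and $\I_\tau=\bigcup_n\I_{\tau^\frown n}$. For $s\in\finN$ and $a\subseteq\N$, call the triple $(s,\tau,a)$ \emph{good} if $s\cup x\in\I_\tau$ for all $x\in\I\res a$. Thus $(\emptyset,\emptyset,\N)$ is good.

Suppose that $(s,\tau,a)$ is good and $k\in a$. Then $\I\res a$ is covered by the hereditary families $\HH_n=\{x:s\cup\{k\}\cup x\in\I_{\tau^\frown n}\}$. By Lemma \ref{cover} we can fix a finite family $\mathcal P(s,\tau,a,k)$, with union $a$, such that for each of its members $b$ the triple $(s\cup\{k\},\tau^\frown n,b)$ is good for some $n$.

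Let $\A$ be the least family such that $\N\in\A$ and $\mathcal P(s,\tau,a,k)\subseteq\A$ whenever $a\in\A$, $k\in a$ and $(s,\tau,a)$ is good. It is countable, say $\A=\{d_j:j\in\N\}$. Put $\pi(n)=\{j:n\in d_j\}$.

Let $y$ be infinite and suppose that $(\pi(n))_{n\in y}$ converges. This means that for each $a\in\A$, either $y\subseteq^*a$ or $y\cap a$ is finite. We define a tree of finite sets $T$, together with good triples $(s,\tau_s,a_s)$ for $s\in T$, such that $a_s\in\A$ and $y\subseteq^*a_s$. Start with $(\emptyset,\emptyset,\N)$. Given $s\in T$, let $\suc_T(s)=a_s/s$. For $k\in a_s/s$, some $b\in\mathcal P(s,\tau_s,a_s,k)$ has infinite intersection with $y$, and then $y\subseteq^*b$. Let $a_{s\cup\{k\}}=b$, and let $\tau_{s\cup\{k\}}$ be an extension of $\tau_s$ by one term which makes the new triple good.

We check that $[T]\subseteq\I$. Let $z\in[T]$, let $s_j$ consist of its first $j$ elements, and put $w=\bigcup_j\tau_{s_j}\in\baire$. Goodness, applied to $x=\emptyset$, gives $w_j$ extending $\tau_{s_j}$ with $s_j\subseteq f(w_j)$. Since $w_j\to w$ and $f$ is continuous, $z\subseteq f(w)$. Thus $z\in\I$. As $y\subseteq^*\suc_T(s)$ for every $s\in T$, Lemma \ref{qplus} gives $y\in\I$.

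For the last assertion we use a Sierpi\'nski coloring, as in \cite{GU}. For $m<n$, let $c\{m,n\}=1$ if and only if $\pi(m)\le\pi(n)$ lexicographically. Along any $y\in hom(c)$ the map $\pi$ is lexicographically monotone, and hence it converges.
\end{proof}

\begin{theorem}\label{noRamsey}
For every tall analytic ideal $\I$ there are $x\in\I^+$ and $c:[\N]^2\to2$ with $hom(c)\cap[x]^\omega\subseteq\I$. That is, no tall analytic ideal is Ramsey.
\end{theorem}

\begin{proof}
If $\I$ is weakly selective, take $x=\N$ and apply Theorem \ref{ws}. Otherwise, fix a partition of some $x\in\I^+$ which witnesses the failure of weak selectivity. Give a pair color $1$ exactly when it lies in one piece. A homogeneous subset of $x$ either lies in one piece or meets each piece at most once, and in both cases it is in $\I$.
\end{proof}

By the universality of the random graph, the conclusion says that $\mathcal R\le_K\I\res x$ in the Kat\v etov order (see \cite{HMTU}).

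\subsection{Coanalytic ideals and clopen partitions}\label{sec:coan}

We state the next theorem for families which need not be ideals, since part (ii) will be used in that form in Section \ref{sec:neg}.

\begin{theorem}\label{dichotomy}
Let $r\in\cantor$, and let $\D\subseteq\cantor$ be a nonempty $\Pi^1_1(r)$ family such that $x\subseteq^*y\in\D$ implies $x\in\D$. Suppose that no $F_\sigma$ ideal contains $\D$. Then
\begin{itemize}
\item[(i)] $hom(\OO)\subseteq\D$ for some clopen $\OO\subseteq\infiN$;
\item[(ii)] $\D$ has an infinite member in $\Delta^1_1(r)$.
\end{itemize}
\end{theorem}

Part (ii) contains the theorem of Monin and Patey \cite{MP} that every set, or its complement, has an infinite subset $y$ with $\omega_1^y=\omega_1^{CK}$. To see this, let $\D$ be the family of sets with no such subset.

We begin with a way of producing clopen sets. Let $\N^*$ be the set of ultrafilters. For clopen $\OO\subseteq\infiN$ put $\widehat\OO=\{\U\in\N^*:\OO\text{ is $\U$-large}\}$, and let $\BB$ be the collection of all sets $\widehat\OO$.

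\begin{lemma}\label{algebra}
The collection $\BB$ is a $\sigma$-algebra on $\N^*$, and it has the following properties.
\begin{itemize}
\item[(a)] If $a:\N^*\to\cantor$ is $\BB$-measurable, then $\{\U:a(\U)\in\U\}\in\BB$.
\item[(b)] Let $A_m:\N^*\to\cantor$, for $m\in\N$, be $\BB$-measurable maps with $A_m(\U)\in\U$ for all $m$ and $\U$. Then there is a clopen $\OO$ such that each $y\in hom(\OO)$ diagonalizes $(A_m(\U))_m$ for some $\U$.
\end{itemize}
\end{lemma}

\begin{proof}
By Theorem \ref{Louveau}, the map $\OO\mapsto\widehat\OO$ preserves complements and finite intersections. So $\BB$ is an algebra. Given clopen sets $\OO_n$, define the clopen set
\[
\nabla_n\OO_n=\{y\in\infiN:y\setminus\{\min y\}\in\OO_{\min y}\}.
\]
We claim that
\begin{equation}\label{nabla}
\nabla_n\OO_n\text{ is $\U$-large}\iff\{n:\OO_n\text{ is $\U$-large}\}\in\U.
\end{equation}
Let $b$ be the set on the right, and suppose that $b\in\U$. For $n\in b$ choose a $\U$-tree $T_n$ with $[T_n]\subseteq\OO_n$. Then $\{\emptyset\}\cup\{\{n\}\cup s:n\in b,\ s\in T_n,\ s\subseteq\N/n\}$ is a $\U$-tree whose branches lie in $\nabla_n\OO_n$. If $b\notin\U$, the same argument applies to the complements. This proves \eqref{nabla}.

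Hence $\{\U:\{n:\U\in E_n\}\in\U\}\in\BB$ for every sequence $(E_n)_n$ in $\BB$. For an increasing sequence this set is $\bigcup_nE_n$, so $\BB$ is a $\sigma$-algebra. Taking $E_n=\{\U:n\in a(\U)\}$ gives (a).

For (b), choose clopen sets $\OO_{m,n}$ with $\widehat\OO_{m,n}=\{\U:n\in A_m(\U)\}$, and let $\OO=\nabla_m\nabla_n\OO_{m,n}$. By \eqref{nabla}, $\OO$ is $\U$-large for every $\U$. Let $y\in hom(\OO)$ and take $\U$ with $y\in\U$. Since $[y]^\omega$ is $\U$-large, it meets $\OO$, and so $[y]^\omega\subseteq\OO$. For $m<n$ in $y$, it follows that $[y/n]^\omega\subseteq\OO_{m,n}$. Thus $\OO_{m,n}$ is $\U$-large, that is, $n\in A_m(\U)$.
\end{proof}

Now fix $\D$ and $r$ as in Theorem \ref{dichotomy}. Choose a nonempty $r$-recursive tree $S$ on $\N\times\N$ such that an infinite set $y$ is outside $\D$ if and only if $(e_y,w)$ is a branch of $S$ for some $w\in\baire$. Let
\[
P=\{(s,\tau)\in\finN\times\N^{<\omega}:|\tau|\le|s|\text{ and }(e_s\res|\tau|,\tau)\in S\}.
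\]
For $p=(s,\tau)$ and $q=(t,\sigma)$ in $P$ and $a\subseteq\N$, write $p\to_aq$ if $s$ is an initial segment of $t$, $t\setminus s\subseteq a$, and $\sigma$ properly extends $\tau$. For $p\in R\subseteq P$ put
\[
K(p,R)=\{a\subseteq\N:\text{there is no $q\in R$ with }p\to_aq\}.
\]
This family is closed and hereditary, and it can only grow when $R$ shrinks.

Call a tuple $(m,p_1,\dots,p_k)$, where $m\in\N$ and $p_1,\dots,p_k\in R$, a \emph{pattern for $R$} if $\N/m$ has a partition into sets $a_1,\dots,a_k$ with $a_i\in K(p_i,R)$. The $p_i$ may repeat and the $a_i$ may be empty.

\begin{claim}\label{pattern}
Every nonempty $R\subseteq P$ has a pattern.
\end{claim}

\begin{proof}
Otherwise the finite sets and the families $K(p,R)$, for $p\in R$, generate a proper ideal $\J$. It is $F_\sigma$, being generated by countably many compact families. Let $a\notin\J$. Then $a$ is in no $K(p,R)$, so there is a chain $(s_0,\tau_0)\to_a(s_1,\tau_1)\to_a\cdots$ in $R$. The set $y=\bigcup_js_j$ is infinite, and $(e_y,\bigcup_j\tau_j)$ is a branch of $S$. So $y\notin\D$. Since $y\subseteq s_0\cup a$, also $a\notin\D$. Thus $\D\subseteq\J$, contrary to the hypothesis.
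\end{proof}

Fix an $r$-recursive list, of type $\omega$, of all tuples $(m,p_1,\dots,p_k)$ with $m\in\N$ and $p_i\in P$. Given a nonempty $R$, take the first pattern for $R$ in this list. Then take the lexicographically least partition witnessing it, viewed as a function $\N/m\to\{1,\dots,k\}$. Denote the resulting sequence $((p_1,a_1),\dots,(p_k,a_k))$ by $\Gamma(R)$. The partitions witnessing a given tuple form a $\Pi^0_1(r,R)$ subset of $\{1,\dots,k\}^{\N/m}$, uniformly. By K\"onig's lemma, the map $\Gamma$ is therefore arithmetical in $r$.

\begin{definition}
A \emph{run} is a linear order $\prec$ on $P$, together with sets $a_p\subseteq\N$ for $p\in P$, such that for each $p$ the pair $(p,a_p)$ occurs in $\Gamma(R_p)$, where $R_p=\{q\in P:p\preceq q\}$.
\end{definition}

The set of runs is arithmetical in $r$. Runs can be built by transfinite recursion as follows. Let $R^0=P$. If $R^\xi\ne\emptyset$, choose a pair $(p,a)$ in $\Gamma(R^\xi)$, and put $a_p=a$ and $R^{\xi+1}=R^\xi\setminus\{p\}$. Take intersections at limits. When $P$ is exhausted, order its elements by the stage of their removal. The next claim shows that there are no other runs.

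\begin{claim}\label{wo}
The order of every run is a well-order.
\end{claim}

\begin{proof}
Suppose that $q_0\succ q_1\succ\cdots$. The sets $R_{q_j}$ increase with $j$. Let $R$ be their union, and let $\rho$ be a pattern for $R$. For all large $j$, the finitely many elements of $P$ occurring in $\rho$ belong to $R_{q_j}$. For such $j$ the tuple $\rho$ is also a pattern for $R_{q_j}$, because $K(p,R)\subseteq K(p,R_{q_j})$. So the first pattern for $R_{q_j}$ comes no later than $\rho$ in the list. But $q_j$ occurs in that pattern. Hence infinitely many distinct $q_j$ occur in finitely many tuples, which is impossible.
\end{proof}

Given a run, let $A_n$ be the intersection of the sets $a_{(s,\tau)}$ such that $(s,\tau)\in P$, $s\subseteq\{0,\dots,n\}$ and all values of $\tau$ are at most $n$. This intersection is finite, since $|\tau|\le|s|$.

\begin{claim}\label{inD}
For every run, each diagonalization $y$ of $(A_n)_n$ belongs to $\D$.
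\end{claim}

\begin{proof}
Otherwise $(e_y,w)$ is a branch of $S$ for some $w$. Choose $n_0<n_1<\cdots$ in $y$ such that $n_j$ bounds the values of $w\res j$. Put $s_j=y\cap\{0,\dots,n_j\}$ and $q_j=(s_j,w\res j)\in P$. Then
\[
s_{j+1}\setminus s_j\subseteq y/n_j\subseteq A_{n_j}\subseteq a_{q_j},
\]
so $q_j\to_{a_{q_j}}q_{j+1}$. Since $a_{q_j}\in K(q_j,R_{q_j})$, we get $q_{j+1}\prec q_j$ for all $j$. This contradicts Claim \ref{wo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
(i) The orders of runs form an analytic set of well-orders of $P$. By the boundedness theorem \cite[\S31]{Kechris}, their types are less than some $\alpha<\omega_1$.

Each ultrafilter $\U$ determines a run: at stage $\xi$, choose the unique pair $(p,a)$ in $\Gamma(R^\xi)$ with $a\in\U$. Denote the resulting objects by $R^\xi(\U)$, $a_p(\U)$ and $A_n(\U)$, with $R^\xi(\U)=\emptyset$ once the recursion has ended. Note that $A_n(\U)\in\U$.

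We show by induction on $\xi<\alpha$ that $R^\xi(\U)$ and the pair chosen at stage $\xi$ are $\BB$-measurable functions of $\U$. Suppose that $R^\xi$ is measurable. As $\Gamma$ is Borel, $\U\mapsto\Gamma(R^\xi(\U))$ is measurable on the set where $R^\xi(\U)\neq\emptyset$. By Lemma \ref{algebra}(a), for each $i$ the set of those $\U$ for which the $i$-th piece of $\Gamma(R^\xi(\U))$ exists and belongs to $\U$ is in $\BB$. So the chosen pair is measurable, and hence so is $R^{\xi+1}$. Limit stages involve only countable intersections.

Since $\alpha$ is countable, the maps $\U\mapsto a_p(\U)$ and $\U\mapsto A_n(\U)$ are measurable. Now Lemma \ref{algebra}(b) and Claim \ref{inD} give a clopen $\OO$ with $hom(\OO)\subseteq\D$.

(ii) Build a run by the following rule. At stage $\xi$, choose the first pair $(p,a)$ in $\Gamma(R^\xi)$ such that the family consisting of $a$ and the sets chosen earlier has all its finite intersections infinite. Such a pair exists, because the finitely many pieces cover a cofinite set. The statement that a run obeys this rule at every $p\in P$ is arithmetical in $r$. By Claim \ref{wo} and transfinite induction, exactly one run obeys it. So this run is $\Delta^1_1(r)$, by (E4). Its sets $A_n$ are infinite and decreasing, so they have a $\Delta^1_1(r)$ diagonalization. This set is in $\D$ by Claim \ref{inD}.
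\end{proof}

\begin{corollary}\label{coanq}
Every tall coanalytic $q^+$ ideal $\I$ contains $hom(\OO)$ for some clopen $\OO$, and so has a Borel selector.
\end{corollary}

\begin{proof}
By Theorems \ref{dichotomy} and \ref{uniformNW}, it suffices to show that no $F_\sigma$ ideal $\J$ contains $\I$. Suppose that $\J$ does. Take an ultrafilter $\U$ disjoint from $\J$ and, by Lemma \ref{large}, a $\U$-tree $T$ with $[T]\subseteq\I$. Since $\J$ is $p^+$, there is $y\in\J^+$ with $y\subseteq^*A^T_m$ for all $m$. Lemma \ref{qplus} gives $y\in\I\subseteq\J$, a contradiction.
\end{proof}

\begin{corollary}\label{local}
Let $\I$ be a tall ideal which is analytic or coanalytic. There are $x\in\I^+$ and a clopen $\OO$ with $hom(\OO)\cap[x]^\omega\subseteq\I$. In particular, the ideal $\I\res x$ on $x$ has a Borel selector.
\end{corollary}

\begin{proof}
The analytic case is Theorem \ref{noRamsey}. If $\I$ is coanalytic and $q^+$, use Corollary \ref{coanq}. If $\I$ is not $q^+$, then it is not weakly selective, and the coloring defined from a partition in the proof of Theorem \ref{noRamsey} works. The selector comes from Theorem \ref{uniformNW}.
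\end{proof}

\section{Negative results}\label{sec:neg}

In this section we construct the coanalytic ideal. For $r\in\cantor$, let $b_r\subseteq\N$ be the set of codes of the finite initial segments of $r$. The sets $b_r$ are infinite, almost disjoint and uniformly recursive in $r$. A set will be positive when it contains an infinite subset of some $b_r$ which is computationally weak over $r$. We need a notion of weakness which includes some homogeneous set for the Borel set coded by $r$, but excludes all sufficiently sparse sets.

\subsection{Homogeneous sets for Borel partitions}

Fix a recursive coding by which each $r\in\cantor$ determines a linear order $<_r$ on $\N$ and, for each $i\in\N$, sets $\F^r_i\subseteq\finN$ and $Z^r_i\subseteq\{j:j<_ri\}$, in such a way that all such data occur. If $<_r$ is a well-order, define recursively
\[
\OO^r_i=\{y\in\infiN:\text{$y$ has no initial segment in $\F^r_i$, and $y\notin\OO^r_j$ for all }j\in Z^r_i\}.
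\]
Every Borel subset of $\infiN$ equals $\OO^r_0$ for some such $r$. As usual for Borel codes, there are $\Pi^1_1$ formulas in $(r,i,y)$ which express $y\in\OO^r_i$ and $y\notin\OO^r_i$ whenever $<_r$ is a well-order.

Let $Q(r,w)$ hold if one of the following is true:
\begin{itemize}
\item $w$ codes an infinite $<_r$-descending sequence;
\item $<_r$ is a well-order, $w\subseteq b_r$ and $w\in hom(\OO^r_0)$.
\end{itemize}
Then $Q$ is $\Pi^1_1$. We say that a statement holds \emph{for all large $h\in\baire$} if there is $g\in\baire$ such that it holds for every $h$ which eventually dominates $g$. Such statements are closed under countable conjunctions.

The next lemma is a form of Solovay's effective version of the Galvin--Prikry theorem \cite{Solovay}. We include a proof of the form we need.

\begin{lemma}\label{encode}
For every $r$ there is $w$ such that $Q(r,w)$ holds and $\HJ(r\oplus w)\in\Delta^1_1(r,h)$ for all large $h$.
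\end{lemma}

\begin{proof}
Let $\HJ_h(u)$ be the set of all $e$ such that, for every $k\in\N$, the tree $S^u_e$ has no branch bounded pointwise by $h+k$. By K\"onig's lemma, the map $(u,h)\mapsto\HJ_h(u)$ is arithmetical. Choosing a branch in each ill-founded $S^u_e$, we see that for each fixed $u$,
\begin{equation}\label{hj}
\HJ_h(u)=\HJ(u)\quad\text{for all large }h.
\end{equation}
It is therefore enough to find $w$ such that $Q(r,w)$ holds and $w\in\Delta^1_1(r,h)$ for all large $h$. If $<_r$ is ill-founded, it has a descending sequence recursive in $\HJ(r)$, and we are done by \eqref{hj}.

Suppose that $<_r$ is a well-order, and drop the superscripts $r$. Order the pairs $(i,s)\in\N\times\finN$ first by $i$, using $<_r$, and then by a fixed recursive enumeration of $\finN$. This is an $r$-recursive well-order. Along it we choose sets $x_{i,s}$ such that
\begin{itemize}
\item[$(*)$] $x_{i,s}$ is an infinite subset of $b_r/s$, it is almost contained in each earlier set, and the truth value of $s\cup y\in\OO_i$ is the same for all $y\in[x_{i,s}]^\omega$.
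\end{itemize}

At stage $(i,s)$, let $v$ be the join of $r$ and the indexed family of earlier sets. The earlier sets form a $\subseteq^*$-chain of infinite subsets of $b_r$. So there is an infinite $z\subseteq b_r/s$, recursive in $v$, such that $z/n\subseteq x_{j,t}$ whenever $n\in z$ and $(j,t)$ is an earlier pair with $j\le n$ and $t\subseteq\{0,\dots,n\}$. In particular, $z$ is almost contained in each earlier set. Let $\F$ consist of the nonempty finite $t\subseteq z$ such that either $s\cup t$ has an initial segment in $\F_i$, or
\[
s\cup t\cup x_{j,s\cup t}\in\OO_j\quad\text{for some $j\in Z_i$ with }j\le\max t.
\]
Then $\F$ is $\Delta^1_1(v)$.

Let $y\in[z]^\omega$, $n\in y$ and $t=y\cap\{0,\dots,n\}$. If $j\in Z_i$ and $j\le n$, then $y/n\subseteq x_{j,s\cup t}$. So, by $(*)$, we have $s\cup y\in\OO_j$ if and only if $s\cup t\cup x_{j,s\cup t}\in\OO_j$. It follows that $s\cup y\notin\OO_i$ if and only if $y$ has an initial segment in $\F$. By the remark after Theorem \ref{Solovay}, some subset of $z$ recursive in $\HJ(v)$ satisfies $(*)$.

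Let $x_{i,s}$ be the set computed from $\HJ(v)$ by the first program which computes a set satisfying $(*)$. Condition $(*)$ is $\Pi^1_1$ in $v$, $i$, $s$ and the set, so this program can be found uniformly from $\HJ(\HJ(v))$. Thus there is a fixed total arithmetical map $\Psi$ such that, at every stage,
\[
x_{i,s}=\Psi\bigl(i,s,\HJ(\HJ(v))\bigr).
\]

Now carry out the recursion given by this formula with $\HJ_h$ in place of $\HJ$. By (E4), the resulting family is $\Delta^1_1(r,h)$. For all large $h$, equation \eqref{hj} holds at each of the countably many reals $v$ and $\HJ(v)$ occurring in the original recursion, and then the two recursions agree by induction. So $w=x_{0,\emptyset}$ is as required.
\end{proof}

\subsection{A coanalytic tall ideal without a tall analytic subset}

\begin{definition}
A set $y\subseteq\N$ is \emph{$r$-high} if there is $w\in\Delta^1_1(r,y)$ such that $Q(r,w)$ holds and $\omega_1^{r\oplus w}<\omega_1^{r\oplus y}$. Otherwise $y$ is \emph{$r$-low}.
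\end{definition}

\begin{lemma}\label{low}
The relation ``$y$ is $r$-low'' is $\Sigma^1_1$, and the following hold for every $r$.
\begin{itemize}
\item[(a)] If $y$ is $r$-low and $z\in\Delta^1_1(r,y)$, then $z$ is $r$-low.
\item[(b)] If $\omega_1^{r\oplus y}=\omega_1^r$, then $y$ is $r$-low.
\item[(c)] Some $r$-low set $w$ satisfies $Q(r,w)$.
\item[(d)] There is $g\in\baire$ such that every infinite $y$ with $e_y\ge g$ is $r$-high.
\end{itemize}
\end{lemma}

\begin{proof}
The complexity bound follows from (E1). Part (a) follows from (E3) and the transitivity of hyperarithmetical reducibility. Part (b) holds because $\omega_1^{r\oplus w}\ge\omega_1^r$ for every $w$. For (c), note that $Q(r,w)$ has a solution by Lemma \ref{encode}, and choose one with $\omega_1^{r\oplus w}$ least. For (d), take $w$ as in Lemma \ref{encode}. If $e_y$ is large, then $\HJ(r\oplus w)\in\Delta^1_1(r,y)$. By (E3), $w$ then witnesses that $y$ is $r$-high.
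\end{proof}

\begin{theorem}\label{example}
There is a tall $\Pi^1_1$ ideal $\I$ on $\N$ such that
\begin{itemize}
\item[(i)] no analytic subset of $\I$ is tall;
\item[(ii)] $hom(\OO)\not\subseteq\I$ for every Borel set $\OO\subseteq\infiN$.
\end{itemize}
\end{theorem}

\begin{proof}
Let
\[
\I=\{x\subseteq\N:\text{for every $r\in\cantor$, every infinite subset of $x\cap b_r$ is $r$-high}\}.
\]
This family is $\Pi^1_1$ and contains the finite sets. By Lemma \ref{low}(a), $x\subseteq^*x'\in\I$ implies $x\in\I$. Since $b_r$ is $r$-low, $\N\notin\I$.

We show that $\I$ is closed under unions. Suppose that $x_0,x_1\in\I$ and that $y\subseteq(x_0\cup x_1)\cap b_r$ is infinite and $r$-low. The family $\D=\{a\subseteq\N:e_y[a]\in\I\}$ is $\Pi^1_1(y)$ and closed downwards under $\subseteq^*$. It contains the sets $e_y^{-1}[x_0]$ and $e_y^{-1}[x_1]$, whose union is $\N$, so no ideal contains $\D$. By Theorem \ref{dichotomy}(ii), $\D$ has an infinite member $a\in\Delta^1_1(y)$. Then $e_y[a]$ is an infinite subset of $b_r$, and it is $r$-low by Lemma \ref{low}(a). So $e_y[a]\notin\I$, which contradicts $a\in\D$. Thus $\I$ is an ideal.

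To see that $\I$ is tall, let $x$ be infinite. If $x\cap b_r$ is finite for all $r$, then $x\in\I$. Otherwise fix $r$ with $x\cap b_r$ infinite, take $g$ from Lemma \ref{low}(d), and choose an infinite $z\subseteq x\cap b_r$ with $e_z\ge g$. Every infinite $y\subseteq z$ satisfies $e_y\ge g$, and so is $r$-high. For $r'\ne r$ the set $z\cap b_{r'}$ is finite. Hence $z\in\I$.

(i) Let $\C$ be tall and analytic, and choose $r$ such that $\C$ is $\Sigma^1_1(r)$. Then $\C\cap[b_r]^\omega$ is a nonempty $\Sigma^1_1(r)$ set. By (E2) and Lemma \ref{low}(b), it has an $r$-low member. This member is not in $\I$.

(ii) Choose $r$ such that $<_r$ is a well-order and $\OO=\OO^r_0$. By Lemma \ref{low}(c), some $r$-low subset of $b_r$ belongs to $hom(\OO)$. This set is not in $\I$.
\end{proof}

Theorem \ref{example} and Corollary \ref{local} settle the existence of tall closed subsets for coanalytic ideals, both on $\N$ and on a suitable positive set. For the hereditary property of the $\mathbf\Pi^1_2$ ideal in \cite{GU}, they leave the dual class undecided.

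\begin{question}
Does ZFC prove that there is a tall $\mathbf\Sigma^1_2$ ideal $\I$ such that $hom(\OO)\cap[x]^\omega\not\subseteq\I$ for every $x\in\I^+$ and every open $\OO$?
\end{question}

\end{document}
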